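# Connectedness of the space of stability conditions on the local projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be the total space of the canonical bundle of $\mathbb P^2$. We prove that the space of Bridgeland stability conditions on the derived category of sheaves supported on the zero-section is connected, answering a question of Bayer and Macrì. A generic stability condition has a stable object which is a limit of points of $Y$. We bring that object back to a skyscraper sheaf by spherical twists, guided by the extreme weights of an $SL_2$ symmetry. The same reduction classifies spherical objects on the canonical bundle of $\mathbb P^n$ for every $n$.

## 1. Introduction

### 1.1. Results

Let $Y_n$ be the total space of the canonical bundle of $\mathbb P^n$ over $\mathbb C$. Let $\mathcal D_n\subset D^b(Y_n)$ be the full subcategory of complexes with cohomology supported on the zero-section. The threefold $Y_2$ is the *local projective plane*, the crepant resolution of $\mathbb C^3/\mu_3$. Write $\operatorname{Stab}(\mathcal D_2)$ for the three-dimensional complex manifold of stability conditions [Br3] on $\mathcal D_2$ which satisfy the support property.

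**Theorem 1.1.** *The space $\operatorname{Stab}(\mathcal D_2)$ is connected.*

A stability condition is *geometric* if the skyscraper sheaves $\mathcal O_x$, $x\in\mathbb P^2$, are all stable of the same phase. Bayer and Macrì described the component containing the geometric stability conditions, and suggested that it may be the only one of dimension three [BM, §1.7]. By Theorem 1.1, their description applies to the whole space.

**Corollary 1.2.** *$\operatorname{Stab}(\mathcal D_2)$ is simply connected, and is covered by the translates of the closure of the geometric chamber under products of spherical twists. Moreover $\operatorname{Aut}(\mathcal D_2)\cong\mathbb Z\times\Gamma_1(3)\times\operatorname{Aut}(\widehat Y_2)$, where $\widehat Y_2$ is the formal completion along the zero-section.*

One step of the proof works in all dimensions. Let $S_i=\Omega^{n-i}(n-i)[n-i]$, for $0\le i\le n$, pushed forward to $Y_n$. These objects are spherical, and we write $T_i$ for their twists [ST].

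**Theorem 1.3.** *For every $n\ge1$, each spherical object of $\mathcal D_n$ is a shift of $w(S_i)$, for some $i$ and some word $w$ in the $T_j^{\pm1}$.*

### 1.2. Context

Most descriptions of a stability manifold concern one distinguished component. Among local Calabi–Yau categories, connectedness is known for $A_n$ surface singularities [IUU], for the conifold [To], and for the finite-type categories attached to Kleinian singularities and threefold flops [BDL, HW]. In these examples the exceptional locus is a curve. It cannot be expected in general: Nordskova [No] and Ouchi–Yoshida [OY] have recently found infinitely many components for quintic threefolds and for certain weak Fano varieties.

For the local plane, Bridgeland [Br2] constructed an open set of stability conditions from exceptional collections, and [BM] determined the component containing it. Li [Li] did the same for $\mathbb P^2$ itself. To our knowledge, Theorem 1.1 gives the first Calabi–Yau threefold with a compact exceptional divisor whose entire stability manifold is known. The case $n=1$ of Theorem 1.3 is due to Ishii and Uehara [IU].

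### 1.3. Remarks on the proofs

The idea of localising by a symmetry is suggested by the classification of spherical objects on the conifold by Keating and Smith [KS]. They identify an unknown object with a word in known twists. The complexity of the word is measured by morphism spaces, and a symmetry cuts those spaces down to a piece small enough to compute. In their argument, knowledge of the stability manifold is an input. Here we determine that manifold.

Our symmetry group is a subgroup $SL_2\subset SL_{n+1}$, and our measure of complexity is the largest weight occurring in an object. The two highest weight spaces of the endomorphism complex are small. If both are acyclic, one twist simplifies the object (Section 3). In Section 4 we extract from an arbitrary generic stability condition an object to which this applies.

Several other ingredients are borrowed. Equivariant structures on rigid objects were used by Polishchuk [Po2] and Seidel [Se], and reduction of a complexity by twists goes back to [IU]. Lemma 2.4 and Proposition 4.1 adapt results of Abramovich and Polishchuk [AP, Po1], the latter by Langton's method [La]. Proposition 4.2 is a two-variable, equivariant form of the intersection argument of Bridgeland, King and Reid [BKR]. We prove all the versions we need.

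## 2. The local projective space

### 2.1. Twisted complexes

Put $N=n+1$ and $V=\mathbb C^N$, so that $\mathbb P^n$ is the space of lines in $V$. Let $\Lambda=\Lambda^*V$, with $V$ in degree one, and fix a generator $\mathrm{vol}$ of $\Lambda^N$. The Koszul sign rule is in force throughout.

Let $k$ be a commutative $\mathbb C$-algebra. A *twisted complex* over $k$ is a pair $X=(M,\delta)$. Here $M=\bigoplus M_i^p$ is a finite-dimensional complex vector space, graded by a *degree* $p\in\mathbb Z$ and a *charge* $i\in\mathbb Z/N$. We set
$$\hom(X,X')=\bigoplus_{i,d}\operatorname{Hom}(M_i,M'_{i+d})\otimes\Lambda^d\otimes k,$$
and require that $\delta\in\hom(X,X)$ has total degree one and square zero. The differential is $f\mapsto\delta'f-(-1)^{|f|}f\delta$, with cohomology $\operatorname{Ext}^*(X,X')$. We call $d$ the *exterior degree*.

When $k$ is a field, Koszul duality identifies the homotopy category of twisted complexes with the derived category of $\mathbb Z/N$-graded $k[V]$-modules with finite-dimensional total cohomology. Indeed, a twisted complex is a finite-dimensional dg module over the cobar construction of the coalgebra dual to $\Lambda$, which is a free resolution of $k[V]$; see [Ke]. The cohomology module $H^*(X)$ is the cohomology of $M$ for the part of $\delta$ of exterior degree zero. Linear forms act through the part of exterior degree one.

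The derived McKay equivalence [Br1] identifies $\mathcal D_n$ with the twisted complexes over $\mathbb C$ whose cohomology modules are nilpotent. The object $S_i$ becomes $\mathbb C$ in degree $0$ and charge $i$. The sheaf $\mathcal O_x$ has $M_i=\mathbb C$ in degree $0$ for every $i$; the components $M_i\to M_{i+1}\otimes V$ of $\delta$ equal $x$ for $0\le i<n$, and zero for $i=n$. The class of $X$ in $K(\mathcal D_n)$ is given by the Euler characteristics $\chi(M_i)$.

Call $X$ *minimal* if $\delta$ has no part of exterior degree zero, so that $M=H^*(X)$. By Gaussian elimination, every twisted complex over $\mathbb C$ is isomorphic to the sum of a minimal one and a contractible one. A homotopy equivalence between minimal complexes is an isomorphism. For a minimal object of $\mathcal D_n$, the element $\delta$ is strictly triangular in a suitable homogeneous basis.

Taking the supertrace of the coefficient of $\mathrm{vol}$ in a composition gives a perfect pairing of complexes
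$$\hom(X',X)\otimes\hom(X,X')\longrightarrow\mathbb C[-N].\tag{2.1}$$
The twists are
$$T_iX=\operatorname{Cone}\big(\hom(S_i,X)\otimes S_i\to X\big),\qquad T_i^{-1}X=\operatorname{Cone}\big(X\to\hom(X,S_i)^*\otimes S_i\big)[-1].$$

**Lemma 2.1.** *Let $X$ be minimal. Inside $\hom(S_i,X)=\bigoplus_dM_{i+d}\otimes\Lambda^d$, let $K^+$ be the subcomplex where $d>0$, and let $K^-$ be the quotient complex where $d<N$. Then*
$$H^*(T_iX)_i=H^*(K^+)[1],\qquad H^*(T_i^{-1}X)_i=H^*(K^-)[N-1].$$
*The twists change neither the cohomology in the other charges nor the multiplication maps between two such charges.*

*Proof.* In charge $i$ and exterior degree zero, $T_iX$ is the cone of the surjection $\hom(S_i,X)\to M_i$. For $T_i^{-1}$, use (2.1) to identify $\hom(X,S_i)^*$ with $\hom(S_i,X)[N]$. The map from $M_i$ then becomes the inclusion of $M_i\otimes\Lambda^N$. The last claim holds because the maps $X\to T_iX$ and $T_i^{-1}X\to X$ have cones concentrated in charge $i$. ∎

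### 2.2. Equivariant objects

The group $SL(V)$ acts on twisted complexes through $\Lambda$. Write $V=\mathbb Ca\oplus\mathbb Cb\oplus W$, and let $G=SL_2$ act in the standard way on $\langle a,b\rangle$ and trivially on $W$. *Weights* refer to the diagonal torus, with $a$ of weight $1$ and $b$ of weight $-1$. We write $E(r)$ for the weight $r$ part of a representation $E$. A Weyl element $s\in G$ exchanges the weights $r$ and $-r$. The algebra $\Lambda$ has weights $-1,0,1$, and $\Lambda(1)=a\,\Lambda^*W$.

An *equivariant* twisted complex has a representation of $G$ on $M$, preserving both gradings, for which $\delta$ is invariant. Since $G$ is reductive, minimal models and Lemma 2.1 work equivariantly. The twists take equivariant objects to equivariant objects, and preserve $\operatorname{Ext}^*$ as a representation.

**Lemma 2.2.** *Let $f\colon A\to X$ be a morphism in $\mathcal D_n$ with $X$ equivariant. Suppose that for each $g\in G$ there is an isomorphism $gA\cong A$ taking $gf$ to $f$. Then $A$ has an equivariant model on which $f$ is represented by an invariant cocycle.*

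*Proof.* Take $A=(M,\delta)$ minimal, and let $\Gamma$ be the algebraic group of invertible degree zero elements of $\hom(A,A)$, not necessarily closed. The stabiliser of $\delta$ in $\Gamma\rtimes G$ acts on $\operatorname{Ext}^0(A,X)$. By assumption, the subgroup fixing $f$ surjects onto $G$. As $G$ is semisimple and simply connected, Levi's theorem gives an algebraic section of this surjection.

The unipotent radical of $\Gamma\rtimes G$ consists of the elements of $\Gamma$ congruent to $1$ modulo $\Lambda^{>0}$. A Levi subgroup is $GL(M)\times G$, where $GL(M)$ denotes graded automorphisms. By Mostow's theorem [Mo], the unipotent radical conjugates our section into this subgroup. This gives a representation on $M$ fixing the conjugated $\delta$ and the class of $f$. An invariant class has an invariant representative. ∎

### 2.3. Stability conditions

For $\sigma=(Z,\mathcal P)$, let $\phi^\pm(X)$ be the extreme phases of the Harder–Narasimhan (HN) factors of $X$. The *mass* $m(X)$ is the sum of $|Z|$ over these factors. We use three standard facts.

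- The map $\sigma\mapsto Z$ is a local homeomorphism to $\operatorname{Hom}(K(\mathcal D_2),\mathbb C)$.
- By the support property, objects of bounded mass have only finitely many possible lists of classes of HN factors.
- For a triangle $X'\to X\to X''$ one has $m(X)\le m(X')+m(X'')$ [Ik, Proposition 3.3].

**Theorem 2.3** ([BM, Theorems 1–3 and 2.5]). *The set $\mathcal U$ of geometric stability conditions is connected. Its component $\operatorname{Stab}^\dagger$ is simply connected, and is covered by the translates of $\overline{\mathcal U}$ under products of spherical twists. The autoequivalences preserving $\operatorname{Stab}^\dagger$ form a group $\mathbb Z\times\Gamma_1(3)\times\operatorname{Aut}(\widehat Y_2)$, which contains $T_{\mathcal O_{\mathbb P^2}}$ and $\otimes\,\mathcal O(1)$.*

Since $T_{\mathcal O_{\mathbb P^2}}(\mathcal O_{\mathbb P^2}(1))=\Omega^1(1)[1]$, all three twists $T_i$ preserve $\operatorname{Stab}^\dagger$.

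**Lemma 2.4.** *$SL(V)$ fixes every point of $\operatorname{Stab}(\mathcal D_2)$.*

*Proof.* It suffices to treat a unipotent one-parameter subgroup $(g_u)_{u\in\mathbb C}$. Let $\theta\in\mathbb R$ be such that the line $\mathbb Re^{i\pi\theta}$ contains no non-zero value of $Z$; this excludes countably many $\theta$. We claim that if $X$ lies in $\mathcal P(>\theta)$, respectively $\mathcal P(\le\theta)$, then so does $g_uX$ for all but finitely many $u$.

Choose a minimal model of $X$, with a basis $e_1,\dots,e_r$ such that $\delta e_\alpha$ involves only $e_\beta$ with $\beta<\alpha$. The element $g_u\delta$ is triangular in the same way, and is polynomial in $u$, of degree at most $D$ say. It therefore makes the span of the $e_\alpha u^j$ with $0\le j\le l+(r-\alpha)D$ into an object $E_l$ of $\mathcal D_2$. For distinct $u_1,\dots,u_l$, multiplication by $u$ and by $\prod(u-u_j)$ gives triangles
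$$E_{l-1}\to E_l\to X,\qquad E_0\to E_l\to\bigoplus_jg_{u_j}X.$$

Suppose $X\in\mathcal P(>\theta)$. For any object $E$, let $\rho(E)$ be the sum of $|\operatorname{Im}(e^{-i\pi\theta}Z(A))|$ over its HN factors $A$ of phase at most $\theta$. The function $\operatorname{Im}(e^{-i\pi\theta}Z)$ is additive and non-negative on the heart $\mathcal P(\theta,\theta+1]$. So the long exact cohomology sequence shows that $\rho$ is subadditive on triangles. As $\rho(X)=0$, we get
$$\sum_j\rho(g_{u_j}X)\le\rho(E_0)+\rho(E_0[1]),$$
a bound independent of $l$. The objects $g_uX$ are iterated extensions of the same shifted simples, so they have bounded mass. Hence $\rho(g_uX)$ takes finitely many values, and vanishes for all but finitely many $u$. This proves the claim for $\mathcal P(>\theta)$. For $\mathcal P(\le\theta)$, sum over the factors of phase greater than $\theta$ instead.

Now let $X$ be semistable of phase $\phi$. Suppose that the top HN factor $A\to g_vX$ has larger phase, and choose $\theta$ as above between the two phases. For general $u$ we obtain a non-zero map from $g_uA\in\mathcal P(>\theta)$ to $g_{u+v}X\in\mathcal P(\le\theta)$, which is impossible. The bottom factor is treated in the same way, so $g_vX\in\mathcal P(\phi)$. ∎

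## 3. A localisation argument

In this section $n\ge1$ is arbitrary. The *level* of a non-zero equivariant object $X$ is the largest weight in $H^*(X)$.

**Proposition 3.1.** *Let $X\in\mathcal D_n$ be non-zero and equivariant, and suppose that $\operatorname{Ext}^*(X,X)$ has no weight greater than one. Then $wX$ has level zero for some word $w$ in the $T_i^{\pm1}$.*

Let $X=(M,\delta)$ be minimal and equivariant, of level $\ell$, and put $U=M(\ell)$. The two highest possible weights of $\hom(X,X)$ are $2\ell+1$ and $2\ell$. We examine them in turn.

### 3.1. The highest weight

**Lemma 3.2.** *If $\operatorname{Ext}^*(X,X)$ vanishes in weight $2\ell+1$, then $U$ is concentrated in a single charge.*

*Proof.* Let $\delta_0\in\operatorname{End}(M)\otimes\Lambda^*W$ be obtained from $\delta$ by setting $a=b=0$. It squares to zero, preserves weights, and commutes with $s$. Let $\delta_U$ be its restriction to $U$.

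An element of weight $2\ell+1$ has the form $af$ with $f\in\operatorname{Hom}(M(-\ell),M(\ell))\otimes\Lambda^*W$. Only $\delta_0$ contributes to its differential. Indeed, terms of $\delta$ containing $a$ are killed by $a^2=0$, and terms containing $b$ but not $a$ raise the weight in $M$, so compose to zero with $f$. Identifying $M(-\ell)$ with $U$ by $s$, we find that
$$\bigoplus_i\ \bigoplus_{d=1}^{N-1}\operatorname{Hom}(U_i,U_{i+d})\otimes\Lambda^{d-1}W,\quad\text{with differential }[\delta_U,-],\tag{3.1}$$
is acyclic.

Suppose $\delta_U\ne0$, and let $e\ge1$ be its lowest exterior degree. For $\xi\in W^*$, contraction $\iota_\xi$ is a derivation. Applying it to $\delta_U^2=0$ shows that $\iota_\xi\delta_U$ is a cocycle of (3.1). For suitable $\xi$ it has a non-zero term in $\Lambda^{e-1}W$. But all coboundaries lie in $\Lambda^{\ge e}W$, a contradiction.

So $\delta_U=0$, and (3.1) is the zero space. Since $\Lambda^{d-1}W\ne0$ for $1\le d\le N-1$, the space $U$ cannot meet two different charges. ∎

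### 3.2. The next weight

Assume now that $\ell\ge1$, and that $\operatorname{Ext}^*(X,X)$ vanishes in weights $2\ell$ and $2\ell+1$. Let $i$ be the charge of $U$. The weight one part of $\Lambda$ lies in exterior degrees $1,\dots,N-1$, so $\hom(S_i,X)$ has no weight greater than $\ell$. Splitting by exterior degree, we have
$$\hom(S_i,X)(\ell)=U\oplus Q\oplus U\,\mathrm{vol},\qquad\hom(X,S_i)(\ell)=U'\oplus Q'\oplus U'\,\mathrm{vol}.$$
Here $U'=M(-\ell)^*$, and $Q,Q'$ are the parts of exterior degree strictly between $0$ and $N$. All elements of $Q$ and $Q'$ are divisible by $a$.

The differential raises exterior degree, so $Q$ and $Q'$ are subquotient complexes. Let $H$ and $H'$ be their cohomologies. The differential induces maps
$$\alpha\colon U\to H,\qquad\beta\colon H\to U\,\mathrm{vol},\qquad\alpha'\colon U'\to H'.$$
The pairing (2.1), composed with $s$ in one variable, puts the two displayed complexes in duality. It pairs $Q'$ with $Q$, and $U'$ with $U\,\mathrm{vol}$. Thus $H'\cong H^*$, and $\alpha'$ is the transpose of $\beta$ up to signs.

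**Lemma 3.3.** *We have $H\ne0$, and either $\beta$ is injective or $\alpha$ is surjective.*

*Proof.* Composition through $S_i$ identifies the weight $2\ell$ part of $\hom(X,X)$ with
$$(U\otimes U')\ \oplus\ (Q\otimes U')\ \oplus\ (U\otimes Q')\ \oplus\ (U\otimes U')\,\mathrm{vol}.\tag{3.2}$$
Any product of an element of $Q\oplus U\,\mathrm{vol}$ with one of $Q'\oplus U'\,\mathrm{vol}$ vanishes, because $a^2=0$. By hypothesis (3.2) is acyclic.

If $H=0$ then also $H'=0$. Acyclicity then gives a degree one isomorphism from the first summand of (3.2) to the last. So the non-zero finite-dimensional graded space $U\otimes U'$ is isomorphic to its own shift by $N-1$, which is absurd.

Suppose that $\beta$ kills a non-zero homogeneous class $[q]$. Then $q$ is closed in $\hom(S_i,X)$. For any homogeneous $u'\in U'$, the Leibniz rule shows that $qu'$ is closed in (3.2). Hence $qu'=df$ for some $f$. Let $f_0$ be the component of $f$ in $U\otimes U'$. Comparing the two middle components, in cohomology, gives
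$$(\alpha\otimes1)f_0=[q]\otimes u',\qquad(1\otimes\alpha')f_0=0.$$
The first equation shows that $[q]$ lies in the image of $\alpha$. Applying $1\otimes\alpha'$ to it shows that $\alpha'u'=0$. As $u'$ was arbitrary, $\alpha'=0$, and so $\beta=0$. The argument therefore applies to every homogeneous class in $H$, and $\alpha$ is surjective. ∎

*Proof of Proposition 3.1.* Suppose $\ell\ge1$, so that Lemmas 3.2 and 3.3 apply. By Lemma 2.1, both $T_iX$ and $T_i^{-1}X$ have level at most $\ell$. The weight $\ell$ parts of their cohomology have dimensions
$$\dim U+\dim H-2\operatorname{rk}\beta\qquad\text{and}\qquad\dim U+\dim H-2\operatorname{rk}\alpha$$
respectively. By Lemma 3.3, one of these equals $\dim U-\dim H<\dim U$. Twists preserve the hypothesis, so we conclude by lexicographic induction on $(\ell,\dim U)$. ∎

## 4. Stable limits of points

In Sections 4 and 5 we take $n=2$ and write $W=\mathbb Cx$. Fix $\sigma=(Z,\mathcal P)\in\operatorname{Stab}(\mathcal D_2)$.

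### 4.1. Semistable reduction

For a twisted complex $L$ over $\mathbb C[[t]]$, write $L_0$ for its central fibre and $L_\eta$ for its fibre over $\mathbb F=\mathbb C((t))$. Let $P$ have $M_i=\mathbb C$ in degree zero for each $i$, with trivial $G$-action, and with components $x,x,tx$ of $\delta$. Then $P_0=\mathcal O_x$, and $P_\eta$ represents a point off the zero-section.

Complexes with finite-dimensional cohomology decompose according to their support in $\operatorname{Spec}\mathbb F[V]^{\mu_3}$. The module $P_\eta$ is supported at a point $y$ different from the origin. It is the only simple module supported there, since $\mu_3$ acts freely away from the origin.

A *model* is an equivariant twisted complex $L$ over $\mathbb C[[t]]$ such that $L_0\in\mathcal D_2$ and $L_\eta$ is equivariantly homotopy equivalent to $P_\eta$. The central fibre of a model has class $[\mathcal O_x]$.

**Proposition 4.1.** *There is a model whose central fibre is $\sigma$-semistable.*

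*Proof.* Consider the models with $m(L_0)\le m(P_0)$ and with all HN phases of $L_0$ in $[\phi^-(P_0),\phi^+(P_0)]$. Let $A\to L_0$ denote the top HN factor. The pair $(\phi^+(L_0),|Z(A)|)$ takes finitely many values on these models. Choose $L$ minimising it lexicographically, and complete to a triangle $A\to L_0\to B$.

By Lemma 2.4 and uniqueness of HN filtrations, Lemma 2.2 applies. So we may take this triangle to be equivariant. After adding contractible summands to $L$ and $B$ and conjugating by a constant isomorphism, we may assume that $L$ has underlying space $A\oplus B$, with
$$\delta=\begin{pmatrix}\delta_A&e\\ c&\delta_B\end{pmatrix},\qquad c\equiv0\pmod t,$$
where $\delta_A,\delta_B$ reduce to the differentials of $A,B$.

Suppose $c=t^kc_k+\cdots$ with $k\ge1$. The equation $\delta^2=0$ says that $c_k\in\hom^1(A,B)$ is an invariant cocycle. We claim it is exact.

If not, conjugate $\delta$ by $\operatorname{diag}(1,t^{-k})$. This gives a model whose central fibre $X'$ lies in a non-split triangle $B\to X'\to A$. Its mass is at most $m(A)+m(B)=m(L_0)$, and its phases lie between $\phi^-(L_0)$ and $\phi=\phi^+(L_0)$. Let $A'$ be its HN factor of phase $\phi$, possibly zero. There are no maps from $\mathcal P(\phi)$ to $B$, so $A'\to A$ is a monomorphism in $\mathcal P(\phi)$. It is not an isomorphism, since the triangle does not split. This contradicts minimality.

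Hence $c_k=dh$ with $h$ invariant. Conjugating by $\left(\begin{smallmatrix}1&0\\ t^kh&1\end{smallmatrix}\right)$ raises the order of vanishing of $c$ and leaves $L_0$ unchanged. Iterating and passing to the $t$-adic limit, we may assume $c=0$. Then $\widehat A=(A,\delta_A)$ and $\widehat B=(B,\delta_B)$ are twisted complexes over $\mathbb C[[t]]$, and there is a triangle
$$\widehat A_\eta\to P_\eta\to\widehat B_\eta.$$
Since $\operatorname{Ext}^{\le0}(A,B)=0$, semicontinuity gives $\operatorname{Ext}^{\le0}(\widehat A_\eta,\widehat B_\eta)=0$. Also $\widehat A_\eta\ne0$, because the semistable object $A$ has non-zero class.

Suppose $\widehat B_\eta\ne0$. If either displayed arrow vanished, the triangle would split and give a non-zero class in $\operatorname{Ext}^{-1}(\widehat A_\eta,\widehat B_\eta)$. So both arrows are non-zero. Therefore the summand of $\widehat A_\eta$ supported at $y$ has top cohomology in a degree $p\ge0$, and that of $\widehat B_\eta$ has bottom cohomology in a degree $p'\le0$. The first of these modules surjects onto $P_\eta$, and the second contains $P_\eta$. The composite is a non-zero class in $\operatorname{Ext}^{p'-p}(\widehat A_\eta,\widehat B_\eta)$, a contradiction.

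So $\widehat B_\eta=0$, and $\widehat A$ is a model with semistable central fibre $A$. ∎

### 4.2. Self-extensions of the limit

**Proposition 4.2.** *Let $L$ be a model whose central fibre $X$ satisfies $\operatorname{Ext}^{<0}(X,X)=0$ and $\operatorname{Ext}^0(X,X)=\mathbb C$. Then $\operatorname{Ext}^*(X,X)$ has no weight greater than one, and its weight one part has dimension two.*

*Proof.* By (2.1), all non-zero weights of $\operatorname{Ext}^*(X,X)$ occur in degrees $1$ and $2$. Let $R=\mathbb C[[t_1,t_2]]$, with maximal ideal $\mathfrak m$, and let $C=\hom(L(t_1),L(t_2))$. This is a bounded complex of finite free $R$-modules with central fibre $\hom(X,X)$. So for $r\ge1$, the complex $C(r)$ is homotopy equivalent to a two-term complex
$$F^1\xrightarrow{\ D_r\ }F^2,\qquad\operatorname{rk}F^j=\dim\operatorname{Ext}^j(X,X)(r),$$
where $D_r$ has entries in $\mathfrak m$.

At the generic points of the two coordinate axes, $C$ is acyclic, because $P_\eta$ and $X$ have disjoint supports. After inverting $t_1t_2$, it is equivariantly equivalent to $\hom(P(t_1),P(t_2))$. This has no weight greater than one. Its weight one part is a $3\times3$ matrix, sending $(f_i)$ to
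$$\big(c_{i+1}(t_2)f_i-f_{i+1}c_i(t_1)\big)_i,\qquad(c_0,c_1,c_2)=(1,1,t),$$
with determinant $\pm(t_1-t_2)$.

It follows that each $D_r$ is square. For $r\ge2$, its determinant lies in no height one prime of $R$. It is thus a unit, and $D_r$ has size zero. For $r=1$, the determinant is a unit times $t_1-t_2$. This lies in $\mathfrak m\setminus\mathfrak m^2$, so $D_1$ has size one. ∎

## 5. Proof of Theorem 1.1

Call $X\in\mathcal D_2$ *point-like* if it has class $[\mathcal O_x]$, with $\operatorname{Ext}^{<0}(X,X)=0$ and $\operatorname{Ext}^0(X,X)=\mathbb C$. Since $\chi(S_i,\mathcal O_x)=1-3+3-1=0$, this property is preserved by the $T_i^{\pm1}$. For $j\in\mathbb Z/3$, consider the condition

> $(\ast_j)$ The spaces $H^*(X)_{j+1}$ and $H^*(X)_{j+2}$ are one-dimensional and lie in degree zero, and multiplication from the first to the second is non-zero.

### 5.1. Objects of level zero

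**Lemma 5.1.** *Let $X$ be point-like and equivariant of level zero, and suppose that $\operatorname{Ext}^*(X,X)(1)$ has dimension two. Then an even shift of $X$ satisfies $(\ast_j)$ for some $j$.*

*Proof.* Take $X=(M,\delta)$ minimal, so that $G$ acts trivially on $M$. By invariance, $\delta\equiv x\nu$ modulo $ab$, for a nilpotent endomorphism $\nu$ of $M$ of degree $0$ and charge $1$. The weight one part of $\hom(X,X)$ is, up to sign,
$$[\nu,-]\colon\ \bigoplus_i\operatorname{Hom}(M_i,M_{i+1})\longrightarrow\bigoplus_i\operatorname{Hom}(M_i,M_{i+2}).$$
The two terms have equal dimension, so the kernel is one-dimensional. Each $M_i$ is non-zero, so $\nu\ne0$. Hence every endomorphism of charge $1$ commuting with $\nu$ is a multiple of $\nu$.

Decompose $M$ into homogeneous Jordan blocks. The restriction of $\nu$ to each block commutes with $\nu$, so exactly one block $\Sigma$ has length $l\ge2$. As $\nu^4$ is a multiple of $\nu$, we have $l\le4$. Say $\Sigma$ occupies the charges $k,\dots,k+l-1$.

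For two distinct blocks, the map sending the generator of the first to the last vector of the second commutes with $\nu$. It therefore cannot have charge $1$. So all blocks of length one have the same charge $j$, with $j\ne k+1$ and $j\ne k+l-2$. Thus $j=k+2$ if $l=2$; $j\in\{k,k+2\}$ if $l=3$; and $j=k$ if $l=4$. If there are no blocks of length one, then $l\ge3$ and we put $j=k$.

In every case the charges $j+1$ and $j+2$ are each occupied once, by consecutive vectors of $\Sigma$. Their common degree is even, since $\chi(M_{j+1})=1$. ∎

**Lemma 5.2.** *If $X$ is point-like and satisfies $(\ast_j)$, then $wX$ is a skyscraper sheaf for some word $w$ in the $T_i^{\pm1}$.*

*Proof.* By Lemma 2.1, $T_j^{\pm1}$ preserves $(\ast_j)$. Replace $X$ by a twist $T_j^kX$ minimising $q=\max\{|p|:H^p(X)\ne0\}$, and take a minimal model. We show that $q=0$.

Let $v\in V$ be the non-zero component $M_{j+1}\to M_{j+2}\otimes V$ of $\delta$. Since $\delta^2=0$, the components
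$$\kappa\colon M_j^0\to M_{j+1}\otimes V,\qquad\kappa'\colon M_{j+2}\to M_j^0\otimes V$$
are killed by wedge product with $v$. So both take values in the multiples of $v$.

Suppose $q\ge1$. There are no non-zero maps from the top cohomology module of $X$ to the bottom one, since these would give negative self-extensions. For $p\ne0$, the module $H^p(X)$ is a sum of copies of $S_j$. The cohomology therefore lies in degrees $[0,q]$ or in degrees $[-q,0]$.

In the first case $\operatorname{Hom}(S_j,H^0(X))=0$, so $\kappa$ is injective and $\dim M_j^0\le1$. By Lemma 2.1, $H^*(T_j^{-1}X)_j$ lies in degrees $[-2,\max(0,q-2)]$. Its part of degree $-2$ is $\ker\kappa=0$.

In the second case $\operatorname{Hom}(H^0(X),S_j)=0$, so $\kappa'$ induces a surjection $M_{j+2}\otimes V^*\to M_j^0$, and again $\dim M_j^0\le1$. Now $H^*(T_jX)_j$ lies in degrees $[\min(0,2-q),2]$. Its part of degree $2$ is the cokernel of that surjection, so vanishes.

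If $q\ge2$, either case contradicts the minimality of $q$. If $q=1$, either case gives $\chi(M_j)\le0$, whereas $\chi(M_j)=1$. So $q=0$.

Thus $X$ is an indecomposable nilpotent module of dimension vector $(1,1,1)$. Exactly one of its three arrows vanishes, and the other two are multiples of $v$. Let $S_i$ be its unique simple quotient. If $i=0$, then $X=\mathcal O_v$.

In general, $H^*(T_i^{-1}X)_i$ is the cohomology of $\mathbb C\to V\to\Lambda^2V$, placed in degrees $-2,-1,0$, with both maps given by $v$. So $T_i^{-1}X$ is a module of the same kind. Its arrow from $i+1$ to $i+2$ is non-zero, and $\operatorname{Hom}(T_i^{-1}X,S_i)=\operatorname{Hom}(X,S_i[-2])=0$. Its simple quotient is therefore $S_{i+1}$. After at most two such steps we reach $\mathcal O_v$. ∎

### 5.2. Conclusion

Call $\sigma$ *generic* if $Z(\mathcal O_x)\ne0$ and the only classes with central charge in $\mathbb R\cdot Z(\mathcal O_x)$ are the multiples of $[\mathcal O_x]$. This excludes countably many proper real algebraic subsets of the space of central charges. So every component of $\operatorname{Stab}(\mathcal D_2)$ contains a generic $\sigma$.

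For such a $\sigma$, Proposition 4.1 gives a model with semistable central fibre $X$. The class $[\mathcal O_x]$ is primitive, so $X$ is stable, and hence point-like. By Propositions 4.2 and 3.1, a word in the twists takes $X$ to an object satisfying the hypotheses of Lemma 5.1. Lemmas 5.1 and 5.2 then give a word $w$ for which $wX$ is a shift of a skyscraper sheaf.

That sheaf is stable for $w\sigma$. The group $SL(V)$ is transitive on $\mathbb P^2$, so by Lemma 2.4 all skyscraper sheaves are $w\sigma$-stable of the same phase. Thus $w\sigma\in\operatorname{Stab}^\dagger$. Since $w$ preserves $\operatorname{Stab}^\dagger$, we conclude that $\sigma\in\operatorname{Stab}^\dagger$.

This proves Theorem 1.1, and Corollary 1.2 follows from Theorem 2.3. ∎

**Remark 5.3.** The essential use of $n=2$ is in Proposition 4.2, where Serre duality leaves only two degrees for non-zero weights. We do not prove connectedness for $\mathcal D_n$ with $n\ge3$. Nor do we prove it for $D^b(\mathbb P^2)$, where points cannot be moved off the zero-section.

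## 6. Classification of sphericals

*Proof of Theorem 1.3.* Let $X=(M,\delta)$ be minimal and spherical. Consider the scheme of all square-zero elements of $\hom^1(X,X)$, with the conjugation action of the group $\Gamma$ from Lemma 2.2. At $\delta$, its tangent space consists of the cocycles, and the tangent space to the orbit consists of the coboundaries. Since $\operatorname{Ext}^1(X,X)=0$, the orbit is open.

The connected group $G$ permutes the finitely many open orbits, so it preserves each of them. Hence $gX\cong X$ for all $g\in G$. Lemma 2.2, applied to the zero morphism, makes $X$ equivariant.

The non-zero groups $\operatorname{Ext}^p(X,X)$ are one-dimensional, so have weight zero. By Proposition 3.1, we may assume after twisting that $X$ has level zero. Lemma 3.2, with $\ell=0$, then shows that $M$ lies in a single charge $i$. Every cohomology module of $X$ is therefore a sum of copies of $S_i$. There is only one such module, since otherwise a map from the top one to the bottom one would give a negative self-extension. As $\operatorname{Ext}^0(X,X)=\mathbb C$, the object $X$ is a shift of $S_i$. ∎
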